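# Global well-posedness of the defocusing cubic wave equation on $\mathbb R^3$ for all $s>1/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\partial_t^2u-\Delta u+u^3=0$ is globally well-posed in $H^s\times H^{s-1}(\mathbb R^3)$ for every $\frac12<s<1$, with no symmetry or smallness assumption. This is the whole subcritical range below the energy space; the previous threshold for general data was $13/18$. For $|u|^{p-1}u$ with $3<p<5$ we prove global well-posedness for $s>s_c+(1-s_c)/(2p)$, where $s_c$ is the scaling exponent. The proof combines a Taylor-remainder representation of nonlinear commutators with a bilinear estimate in which one factor is controlled only by its energy and its flux through null hyperplanes.

## 1. Introduction

Fix $3\le p<5$ and consider real-valued solutions of
$$\partial_t^2u-\Delta u+F(u)=0\quad\text{on }\mathbb R\times\mathbb R^3,\qquad F(u)=|u|^{p-1}u.\tag{1.1}$$
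Write $u[t]=(u(t),u_t(t))$ and $\mathcal H^s=H^s\times H^{s-1}$. The scaling exponent is $s_c=\frac32-\frac2{p-1}$, and (1.1) is locally well-posed for $s_c<s\le1$ [LS]. For $s=1$, conservation of
$$E(u)=\int \tfrac12u_t^2+\tfrac12|\nabla u|^2+\tfrac1{p+1}|u|^{p+1}\,dx$$
makes solutions global. It is a long-standing conjecture that they are global for all $s>s_c$, and even at $s=s_c$.

### Previous results

For the cubic equation with general data, Kenig, Ponce and Vega [KPV] proved global well-posedness for $s>3/4$; see also Gallagher–Planchon [GP] and Bahouri–Chemin [BC]. Roy [R] reached $s>13/18$. For $3<p<5$ the threshold in [KPV] is $s_c+\frac2{7-p}(1-s_c)$. To my knowledge these are the best results for general data.

For radial data, Dodson treated the cubic equation for $s>1/2$ [D1], and then the critical space for $3\le p<5$ [D2, D3].

Su and Zhao [SZ] recently proved global well-posedness and scattering for the cubic Schrödinger equation on $\mathbb R^3$ for all $s>1/2$. They state the nonradial cubic wave problem for $s>1/2$ as an expected extension, which would need bilinear estimates adapted to wave propagation.

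### The result

Put
$$s_p=\frac12\quad\text{if }p=3,\qquad s_p=s_c+\frac{1-s_c}{2p}\quad\text{if }3<p<5.$$

**Theorem 1.** *Let $3\le p<5$ and $s_p<s<1$. For all data in $\mathcal H^s$, equation (1.1) has a unique global solution such that $u[\cdot]\in C(\mathbb R;\mathcal H^s)$ and $u\in L^{2(p-1)}([-T,T]\times\mathbb R^3)$ for every $T$. The solution map is Lipschitz from bounded subsets of $\mathcal H^s$ to $C([-T,T];\mathcal H^s)$. There is $\gamma=\gamma(p,s)$ such that $\|u[0]\|_{\mathcal H^s}\le A$ implies*
$$\|\nabla_{t,x}u(t)\|_{H^{s-1}}\le C(p,s,\gamma,A)\,(1+|t|)^\gamma .\tag{1.2}$$
*If $p=3$, then (1.2) holds for every $\gamma>0$.*

For $p=3$ this settles the subcritical conjecture. The range is optimal up to the endpoint, because the equation is ill-posed for $0<s<1/2$ [CCT]. For $p=4$, where $s_c=5/6$, the threshold drops from $17/18$ to $41/48$. We do not treat the endpoint $s=s_c$, the remaining range $s_c<s\le s_p$ for $p>3$, or scattering.

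### Method and sources

As in the $I$-method [CKSTT], we show that the energy of a smoothed solution $w=P_{\le N}u$ is almost conserved. The error is the commutator $P_{\le N}F(u)-F(w)$.

Our treatment of this commutator comes from Ma, Miao, Song and Zheng [MMSZ], who study log–log blowup for the mass-critical Schrödinger equation. They write such a commutator as a kernel average of a Taylor remainder, so that the linear Taylor term cancels before anything is estimated. (For quadratic nonlinearities compare [CET].) We replace their Gaussian by a kernel that cancels the whole Taylor polynomial (Lemma 2). For $p=3$ no remainder is left; for $p>3$ the remainder determines $s_p$.

These pointwise bounds can be integrated against a cutoff to a null half-space. This lets us control the flux of $w$ through every null hyperplane, as well as its energy.

The main new estimate is Proposition 4. Up to logarithms, any function with bounded energy and null flux obeys the same $L^2_{t,x}$ product estimate against a high-frequency wave as a free finite-energy wave would. The proof uses null frames in the spirit of Tataru [T]. Flux arguments for bilinear estimates of free waves appear in [KRT].

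It follows that $|u|^{p-1}$ is a small potential for high frequencies over polynomially long times. We exploit this through an induction on frequency modelled on [D1, SZ]. The use of low-frequency energy to control high–low interactions, and of a monotone band-limited weight, have Schrödinger counterparts in [SZ].

## 2. Preliminaries

Let $\varrho:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $D=-i\nabla$, let $P_{\le M}=\varrho(|D|/M)$, and let $K_M$ be its convolution kernel. The operator $P_M=P_{\le M}-P_{\le M/2}$ has symbol supported in
$$A_M=\{M/2\le|\xi|\le2M\}.$$
Frequencies $M,N,\mu,\lambda$ are dyadic, and we write $u_M=P_Mu$ and $u_{\le M}=P_{\le M}u$. "Spectrum" means spatial Fourier support. Constants may depend on $p$, $s$ and other fixed exponents.

We use three standard facts [GV, LS].

**(S)** If $f$ has spectrum in $A_M$, then
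$$\|e^{-it|D|}f\|_{L^k(\mathbb R^{1+3})}\lesssim M^{\frac32-\frac4k}\|f\|_2\qquad(4\le k<\infty),\tag{2.1}$$
$$\|e^{-it|D|}f\|_{L^2([0,T];L^\infty)}\lesssim M\log^{1/2}(2+MT)\|f\|_2 .\tag{2.2}$$
The second estimate follows by $TT^*$ from the dispersive kernel bound $M^3(1+M|t|)^{-1}$.

**(E)** Data in $\mathcal H^1$ give global solutions with $u[\cdot]\in C(\mathbb R;\mathcal H^1)$ and $u\in L^p_tL^{2p}_x\cap L^{2(p-1)}_{t,x}$ on bounded time intervals. We call these *finite-energy solutions*.

**(L)** Let $s_c<s<1$. Data of $\mathcal H^s$ norm at most $A$ give solutions in $C_t\mathcal H^s\cap L^{2(p-1)}_{t,x}$ for a time depending only on $A$, with Lipschitz dependence in these norms. Solutions in this class are unique.

We recall the argument for (L). On an interval $I\ni0$ with $|I|\le1$, Strichartz estimates give, for some $c>0$,
$$\|u\|_X:=\|u[\cdot]\|_{L^\infty\mathcal H^s}+\|u\|_{L^4W^{s-\frac12,4}}+|I|^{-c}\|u\|_{L^{2(p-1)}_{t,x}}\lesssim\|u[0]\|_{\mathcal H^s}+\|\Box u\|_{L^{\frac43}W^{s-\frac12,\frac43}}.$$
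Since $F\in C^2$, the fractional product and chain rules [CW] bound $F(u)-F(v)$ in the last norm by
$$C|I|^{c(p-1)}(\|u\|_X+\|v\|_X)^{p-1}\|u-v\|_X.$$
This gives a contraction. Uniqueness follows by applying the $L^{4/3}_{t,x}\to L^4_{t,x}$ estimate to the difference of two solutions.

The next lemma is our higher-order version of the identity in [MMSZ].

**Lemma 2.** *For each $\lambda$ there is a positive measure $\nu_\lambda$ on $\mathbb R^3$, of mass $O(1)$, with the following property. If $\ell\in L^2$ is real and has spectrum in $\{|\xi|\le\lambda/4\}$, then*
$$|(1-P_{\le\lambda})F^{(i)}(\ell)|\le\nu_\lambda*|\lambda^{-1}\nabla\ell|^{p-i},\qquad i=0,1.$$
*If $p=3$, the left side vanishes.*

*Proof.* Let $n=3$ if $p\le4$, and $n=4$ otherwise. Put
$$R_i(a,b)=F^{(i)}(a+b)-\sum_{j=0}^{n-i}\frac{F^{(i+j)}(a)}{j!}\,b^j .$$
If $p=3$, then $R_i=0$. If $p>3$, then $F^{(n)}$ is globally Hölder of order $p-n$, so $|R_i(a,b)|\lesssim|b|^{p-i}$.

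We have $K_\lambda*\ell^j=\ell^j$ for $0\le j\le4$. By the binomial theorem,
$$\int K_\lambda(y)\big(\ell(x-y)-\ell(x)\big)^j\,dy=0\qquad(1\le j\le4).$$
Hence
$$(P_{\le\lambda}-1)F^{(i)}(\ell)(x)=\int K_\lambda(y)\,R_i\big(\ell(x),\ell(x-y)-\ell(x)\big)\,dy .$$
Finally,
$$|\ell(x-y)-\ell(x)|^{p-i}\le|y|^{p-i}\int_0^1|\nabla\ell(x-\rho y)|^{p-i}\,d\rho.$$
So we may take $\nu_\lambda$ to be the image of $C|K_\lambda(y)|(1+\lambda|y|)^p\,dy\,d\rho$ under $(y,\rho)\mapsto\rho y$. ∎

## 3. A bilinear estimate from null flux

In this section $J=[0,\tau]$ with $\tau\le T$. We assume $T,M\ge1$ and set $L=\log(2+MT)$. Spacetime norms and integrals are over $J\times\mathbb R^3$.

For $\omega\in S^2$, let $\pi_\omega$ be the orthogonal projection onto $\omega^\perp$. Define
$$\|G\|_\omega^2=\sup_{\sigma\in\mathbb R}\int_J\int_{\omega^\perp}|G(t,(t-\sigma)\omega+x')|^2\,dx'\,dt .$$
The integral is over the null hyperplane $H_\sigma=\{t-x\cdot\omega=\sigma\}$, and $dx\,dt=dx'\,dt\,d\sigma$. This norm is invariant under spatial translations. Therefore spatial convolution satisfies
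$$\|k*G\|_\omega\le\|k\|_1\|G\|_\omega.\tag{3.1}$$
For $G\in C(J;H^1)$ with bounded spectrum, set
$$\|G\|_{\mathcal F}=\|\nabla G\|_{L^\infty L^2}+\sup_\omega\|\pi_\omega\nabla G\|_\omega .$$

**Lemma 3.** *Let $0<\alpha\le1$, and let $f$ have spectrum in $\{M/3\le\xi\cdot\omega\le2M,\ |\pi_\omega\xi|\le2M\alpha\}$. Then, for every continuous $G$,*
$$\|G\,e^{-it|D|}f\|_{L^2_{t,x}}\lesssim M\alpha L^{1/2}\|G\|_\omega\|f\|_2 .$$

*Proof.* Take $\omega=e_1$. Fix a real smooth function $a(\eta)$ that equals $1$ on $[\frac13,2]\times\{|\eta'|\le2\}$ and is supported in $[\frac14,3]\times\{|\eta'|\le3\}$. Let
$$\mathcal Af=G\,e^{-it|D|}a\big(D_1/M,\,D'/(M\alpha)\big)f.$$
The kernel of $\mathcal A\mathcal A^*$ is $G(t,x)\,\mathcal K(t-\tilde t,x-\tilde x)\,\overline{G(\tilde t,\tilde x)}$. With $\sigma=t-x_1$ and $t_*=M\alpha^2t$,
$$\mathcal K(t,x)=cM^3\alpha^2\int e^{i(-M\sigma\eta_1+M\alpha x'\cdot\eta'-t_*\Phi(\eta))}a(\eta)^2\,d\eta,$$
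where
$$\Phi(\eta)=\frac{|\eta'|^2}{\eta_1+\rho},\qquad\rho=(\eta_1^2+\alpha^2|\eta'|^2)^{1/2}.$$
Near $[\frac14,3]\times\{|\eta'|\le3\}$, all derivatives of $\Phi$ are bounded uniformly in $\alpha$. Its Hessian in $\eta'$ has eigenvalues $1/\rho$ and $\eta_1^2/\rho^3$, so it is uniformly positive definite.

Let $|t|\le T$ and let $C$ be a large constant. If $M|\sigma|\ge C(1+|t_*|)$, two integrations by parts in $\eta_1$ bound the integral by $O((M|\sigma|)^{-2})$. Otherwise $M|\sigma|\le C(1+MT)$, and stationary phase in $\eta'\in\mathbb R^2$ bounds the integral by a constant times
$$(1+|t_*|)^{-1}\lesssim(1+M|\sigma|)^{-1}.$$
Thus $|\mathcal K(t,x)|\le k(\sigma)$ for a function $k$ with $\|k\|_{L^1(\mathbb R)}\lesssim M^2\alpha^2L$.

For compactly supported $g\in L^2_{t,x}$, Young's inequality and Cauchy–Schwarz on each hyperplane give
$$\|\mathcal A^*g\|_2^2\le\iint k(\sigma-\tilde\sigma)\,\|Gg\|_{L^1(H_\sigma)}\|Gg\|_{L^1(H_{\tilde\sigma})}\,d\sigma\,d\tilde\sigma\le\|k\|_1\|G\|_\omega^2\|g\|_{L^2_{t,x}}^2 .$$
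The lemma follows by duality. ∎

**Proposition 4.** *If $G$ has spectrum in $\{|\eta|\le M/8\}$ and $f$ has spectrum in $A_M$, then*
$$\|G\,e^{-it|D|}f\|_{L^2_{t,x}}\lesssim L^{3/2}\|G\|_{\mathcal F}\|f\|_2 .$$

No equation is assumed for $G$.

*Proof.* After a finite decomposition and rotations, we may assume that $\xi_1>0$ and $\xi'/\xi_1\in Q_0=[0,\frac18)^2$ on the spectrum of $f$.

Let $Q\subset Q_0$ be a dyadic square with side $\alpha$ and centre $c_Q$. Let $\omega_Q$ be the unit vector in the direction $(1,c_Q)$, and write $\pi_Q=\pi_{\omega_Q}$. Define
$$\widehat{f_Q}=\mathbf 1_{\{\xi'/\xi_1\in Q\}}\hat f,\qquad v_Q=e^{-it|D|}f_Q,\qquad G_Q=\varrho\Big(\frac{|\pi_QD|}{M\alpha}\Big)G .$$
On the spectrum of $f_Q$ we have $|\pi_Q\xi|\le|\xi-\xi_1(1,c_Q)|\le2M\alpha\le M/4$, and hence $\xi\cdot\omega_Q\ge M/3$. So Lemma 3 applies to $f_Q$.

Choose a dyadic $\alpha_0\le\frac18$ comparable to $(MT)^{-3/2}$. Let $Q^+$ denote the parent of $Q$. Since $G_{Q_0}=G$, telescoping gives
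$$G\,e^{-it|D|}f=\sum_{\alpha_0\le\alpha<1/8}\ \sum_{\operatorname{side}Q=\alpha}(G_{Q^+}-G_Q)v_Q+\sum_{\operatorname{side}Q=\alpha_0}G_Qv_Q.\tag{3.2}$$

*Individual terms.* We have $G_{Q^+}-G_Q=m_Q(D)G$, where
$$m_Q(\eta)=\Big[\varrho\Big(\frac{|\pi_{Q^+}\eta|}{2M\alpha}\Big)-\varrho\Big(\frac{|\pi_Q\eta|}{M\alpha}\Big)\Big]\varrho\Big(\frac{8|\eta|}M\Big).$$
Note that $|\pi_\omega\eta|=|\eta\times\omega|$ and $|\omega_Q-\omega_{Q^+}|\le\alpha$. So $|\pi_Q\eta|$ and $|\pi_{Q^+}\eta|$ differ by at most $M\alpha/4$ when $|\eta|\le M/4$.

Write $\eta=M\zeta_1\omega_Q+M\alpha\zeta'$ with $\zeta'\perp\omega_Q$. Then $m_Q$ is supported in $\{|\zeta_1|\le\frac14,\ 1\le|\zeta'|\le5\}$. Its $\zeta$-derivatives are uniformly bounded, because $|\pi_{Q^+}\omega_Q|\le\alpha$. The vector kernel $k_Q$ with symbol $-im_Q\zeta'/|\zeta'|^2$ therefore satisfies $\|k_Q\|_1\lesssim1$, and
$$G_{Q^+}-G_Q=(M\alpha)^{-1}\,k_Q*\pi_Q\nabla G,$$
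with components contracted. By (3.1) and Lemma 3,
$$\|(G_{Q^+}-G_Q)v_Q\|_{L^2_{t,x}}\lesssim L^{1/2}\|G\|_{\mathcal F}\|f_Q\|_2 .$$

At the last scale, Bernstein's and Sobolev's inequalities give
$$\|G_Q\|_{L^\infty_{t,x}}\lesssim(M^3\alpha_0^2)^{1/6}\|G\|_{L^\infty L^6}\lesssim T^{-1/2}\|G\|_{\mathcal F}.$$
Hence $\|G_Qv_Q\|_{L^2_{t,x}}\lesssim\|G\|_{\mathcal F}\|f_Q\|_2$.

*Summation.* A term of (3.2) indexed by a square $Q$ of side $\alpha$ has spectrum in
$$\{|\xi|\ge3M/8,\ |\pi_Q\xi|\le7M\alpha\}.$$
For fixed $\alpha$ these sets have bounded overlap, since the directions $\omega_Q$ are $c\alpha$-separated. Also $\sum_Q\|f_Q\|_2^2=\|f\|_2^2$. By Plancherel, each scale contributes $O(L^{1/2}\|G\|_{\mathcal F}\|f\|_2)$. There are $O(L)$ scales. ∎

We pass from free waves to more general functions by the standard quadratic-variation argument; compare [HHK]. Let $V_M$ be the space of right-continuous $\varphi:J\to L^2$ with spectrum in $A_M$ for which
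$$\|\varphi\|_V=\sup_t\|g(t)\|_2+\sup_{t_0<\dots<t_k}\Big(\sum_j\|g(t_j)-g(t_{j-1})\|_2^2\Big)^{1/2}<\infty,\qquad g(t)=e^{it|D|}\varphi(t).$$

**Proposition 5.** *Let $\varphi\in V_M$. Then*
$$\|\varphi\|_{L^k_{t,x}}\lesssim M^{\frac32-\frac4k}\|\varphi\|_V\qquad(4\le k<\infty).\tag{3.3}$$
*If $N\ge1$, $G$ has spectrum in $\{|\xi|\le2N\}$, and $\|G\|_{\mathcal F}\lesssim1$, then*
$$\iint|G|^{p-1}|\varphi|^2\lesssim M^{\frac{p-3}2}\log^5(2+MNT)\,\|\varphi\|_V^2.\tag{3.4}$$

*Proof.* First let $v=e^{-it|D|}f$, where $f$ has spectrum in $A_M$. Bernstein's inequality gives
$$\|G_{\le M/16}\|_{L^\infty_{t,x}}\lesssim M^{1/2},\qquad\|G-G_{\le M/16}\|_{L^\infty L^{p-1}}\lesssim M^{\frac12-\frac3{p-1}}.$$
For $G_{\le M/16}$, put $p-3$ powers in $L^\infty$ and apply Proposition 4. For $G-G_{\le M/16}$, use Hölder's inequality and (2.2). The result is
$$\iint|G|^{p-1}|v|^2\lesssim M^{\frac{p-3}2}L^3\|f\|_2^2.\tag{3.5}$$

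Now let $\|\varphi\|_V=1$ and $g=e^{it|D|}\varphi$. For $n\ge0$ define $t_0=0$ and
$$t_{j+1}=\inf\{t>t_j:\|g(t)-g(t_j)\|_2>2^{-n}\},$$
stopping when this set is empty. By right continuity, each increment has norm at least $2^{-n}$. So there are at most $4^n$ increments.

Let $g_n$ be the step function equal to $g(t_j)$ from $t_j$ until the next stopping time. Then $\|g-g_n\|_{L^\infty L^2}\le2^{-n}$. Setting $g_{-1}=0$, we have
$$\varphi=\sum_{n\ge0}\varphi_n,\qquad\varphi_n=e^{-it|D|}(g_n-g_{n-1}).$$
Each $\varphi_n$ consists of $O(4^n)$ free waves on disjoint time intervals, each of $L^2$ norm $O(2^{-n})$.

By (2.1), $\|\varphi_n\|_{L^k_{t,x}}\lesssim M^{3/2-4/k}4^{n/k}2^{-n}$. Summing in $n$ proves (3.3).

By (3.5), and separately by the bound $\|G\|_{L^\infty_{t,x}}\lesssim N^{1/2}$,
$$\big\||G|^{\frac{p-1}2}\varphi_n\big\|_{L^2_{t,x}}\lesssim\min\big\{M^{\frac{p-3}4}L^{3/2},\ NT\,2^{-n}\big\}.$$
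Summing in $n$ proves (3.4). ∎

## 4. Almost conservation over long times

For a solution $u$, put $U_M=u_M+i|D|^{-1}\partial_tu_M$. Then $u_M=\operatorname{Re}U_M$, $\partial_tu_M=|D|\operatorname{Im}U_M$, and
$$e^{it|D|}U_M(t)=U_M(0)-i\int_0^te^{it'|D|}|D|^{-1}P_MF(u(t'))\,dt'.\tag{4.1}$$

**Proposition 6.** *Let $s_c<s<1$ and $\theta>0$. If $p>3$, assume also that $\theta<2p-1$. Let $N$ be sufficiently large in terms of $p,s,\theta$. Suppose a finite-energy solution satisfies*
$$E(u_{\le N})(0)\le1,\qquad\sum_{M>N}M^{2s}\|U_M(0)\|_2^2\le N^{2s-2}.\tag{4.2}$$
*Then for $0\le t\le N^\theta$,*
$$E(u_{\le N})(t)\le2,\qquad\sum_{M>N}M^{2s}\|U_M(t)\|_2^2\lesssim N^{2s-2}.\tag{4.3}$$
*The implicit constant depends only on $p,s,\theta$.*

*Proof.* Choose exponents $\frac{\theta+1}2<r<q$, with $q<p$ if $p>3$. Choose $\delta\in(0,\frac12)$ such that $\frac\theta2+\delta r\le r-\frac12$. Set
$$T=N^\theta,\qquad M_0\in(N^\delta/2,N^\delta]\ \text{dyadic},\qquad\kappa=M_0^{-(5-p)/4}.$$
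Then $\kappa\to0$ as $N\to\infty$, and
$$T^{1/2}(M_0/N)^r\le N^{-1/2}.\tag{4.4}$$
We may assume $2\le M_0<N/32$. Write $w=u_{\le N}$ and $z=u-w$.

Fix a Schwartz function $\psi\ge0$ on $\mathbb R$ with $\int\psi=1$, $\psi(0)>0$, and $\operatorname{supp}\hat\psi\subset[-\frac1{16},\frac1{16}]$. Define
$$\chi_{\omega,\sigma}(t,x)=\int_{-\infty}^{N(t-x\cdot\omega-\sigma)}\psi,\qquad Z_\omega w=(w_t+\omega\cdot\nabla w,\ \pi_\omega\nabla w).$$
Then $0\le\chi_{\omega,\sigma}\le1$ and $0\le\partial_t\chi_{\omega,\sigma}\lesssim N$. As a distribution, $\chi_{\omega,\sigma}$ has spectrum in $\{|\xi|\le N/16\}$.

We make the following bootstrap assumptions on $J=[0,\tau]$, where $\tau\le T$:
$$\sup_JE(w)\le2,\qquad\sup_{\omega,\sigma}\ \frac12\iint\partial_t\chi_{\omega,\sigma}\,|Z_\omega w|^2\le2,\qquad\|z\|_{L^{2(p-1)}_{t,x}}^{p-1}\le\kappa.\tag{4.5}$$
All three quantities are continuous in $\tau$. For the second, this holds because the spatial integral is $O(NE(w))$ uniformly in $\omega,\sigma$. The inequalities are strict at $\tau=0$. It therefore suffices to improve each of them and to prove (4.3) on $J$.

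### Step 1. Flux through each null hyperplane

Fix $\omega$, and let $I(\sigma)=\int_{H_\sigma}|Z_\omega w|^2\,dx'dt$. Since $\psi(0)>0$, (4.5) shows that the integral of $I$ over any interval of length $1/N$ is $O(1/N)$. Since $Z_\omega w=K_{2N}*Z_\omega w$, Cauchy–Schwarz gives
$$I(\sigma)\lesssim\int|K_{2N}(y)|\,I(\sigma+y\cdot\omega)\,dy\lesssim\int\frac{N\,I(\sigma+\rho)}{(1+N|\rho|)^2}\,d\rho\lesssim1 .$$
Thus $\|Z_\omega w\|_\omega\lesssim1$, and so $\|w\|_{\mathcal F}\lesssim1$.

For $\mu\le N/2$ we have $u_{\le\mu}=P_{\le\mu}w$, and hence
$$\pi_\omega\nabla\partial_tu_{\le\mu}=\pi_\omega\nabla P_{\le\mu}(w_t+\omega\cdot\nabla w)-(\omega\cdot\nabla)P_{\le\mu}\pi_\omega\nabla w .$$
By (3.1) and the energy bound, $\|\mu^{-1}\partial_tu_{\le\mu}\|_{\mathcal F}\lesssim1$.

### Step 2. The potential is small

For a weight $W\ge0$ and a function $g$ on $J\times\mathbb R^3$, define
$$[W]=\sup_{M>M_0}\ \sup_{\substack{\varphi\in V_M\\ \|\varphi\|_V\le1}}\frac1M\iint W|\varphi|^2,\qquad\|g\|_Y=\sup_{[W]\le1}\Big(\iint W|g|^2\Big)^{1/2}.$$
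Both quantities are monotone, countably subadditive, and invariant under spatial translation. By Fubini's theorem and Minkowski's inequality, convolution with a measure of mass $O(1)$ is bounded for both. The definitions and Cauchy–Schwarz give
$$\|\varphi\|_Y\le M^{1/2}\|\varphi\|_V\qquad(\varphi\in V_M,\ M>M_0),\tag{4.6}$$
$$\iint W|g_1g_2|\lesssim\kappa\,\|g_1\|_Y\|g_2\|_Y\qquad\text{whenever }[W]\lesssim\kappa.\tag{4.7}$$

For $M>M_0$ we have $\log(2+MNT)\lesssim\log M$, and therefore
$$M^{\frac{p-3}2-1}\log^5(2+MNT)\lesssim M^{-\frac{5-p}4}\le\kappa.$$
So Step 1 and (3.4) give $[|w|^{p-1}]\lesssim\kappa$. They also give $[|\mu^{-1}\partial_tu_{\le\mu}|^{p-1}]\lesssim\kappa$ for $\mu\le N/2$.

Hölder's inequality, (3.3) with $k=4$, and (4.5) give $[|z|^{p-1}]\lesssim\kappa$. Hence $[|u|^{p-1}]\lesssim\kappa$. Moreover, $|k*u|^{p-1}\lesssim|k|*|u|^{p-1}$ whenever $\|k\|_1\lesssim1$. We conclude that
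$$[\,|a|^{p-1}]\lesssim\kappa\tag{4.8}$$
for each of the following functions $a$, uniformly in $\mu$:

- $u$, $u_{\le\mu}$, $\mu^{-1}\nabla u_{\le\mu}$ and $\mu^{-1}\nabla u_\mu$, for all $\mu$;
- $\mu^{-1}\partial_tu_{\le\mu}$ and $\mu^{-1}\partial_tu_\mu$, for $\mu\le N/2$.

For $M>M_0$ put
$$y_M=M^{1/2}\|U_M\|_V,\qquad d_M=M^{1/2}\|U_M(0)\|_2.$$
Since $F(u)\in L^1L^2$ by (E), formula (4.1) gives the qualitative bound
$$y_M\le C(u,T)M^{-1/2}.\tag{4.9}$$
By (4.6) and boundedness of convolutions,
$$\|u_M\|_Y+M^{-1}\|\nabla_{t,x}u_M\|_Y\lesssim y_M.\tag{4.10}$$
For $\lambda\ge M_0$ define
$$\Gamma_\lambda=T^{1/2}\Big(\frac{M_0}\lambda\Big)^q+\sum_{\mu>M_0}\min\Big\{1,\Big(\frac\mu\lambda\Big)^q\Big\}\,y_\mu .$$

### Step 3. The Taylor remainder

Let $\lambda\ge M_0$ and $B_\lambda=\lambda^{-1}|\partial u_{\le\lambda}|$. Here $\partial=\nabla_{t,x}$ if $\lambda\le N/2$, and $\partial=\nabla$ otherwise. We claim that, if $p>3$,
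$$\iint B_\lambda^p\,|g|\lesssim\kappa^{1/2}\,\Gamma_\lambda\|g\|_Y.\tag{4.11}$$
This estimate is not needed when $p=3$.

Let $a_{M_0}=M_0^{-1}|\partial u_{\le M_0}|$, and let $a_\mu=\mu^{-1}|\partial u_\mu|$ for $M_0<\mu\le\lambda$. Then $B_\lambda\le\sum_\mu(\mu/\lambda)a_\mu$. Since $q<p$, Hölder's inequality gives
$$B_\lambda^p\lesssim\sum_{M_0\le\mu\le\lambda}(\mu/\lambda)^q\,a_\mu^p .$$

For $\mu>M_0$, (4.7), (4.8) and (4.10) give $\iint a_\mu^p|g|\lesssim\kappa\,y_\mu\|g\|_Y$.

For $\mu=M_0$, Bernstein's inequality and the energy bound give $\|a_{M_0}(t)\|_{p+1}\lesssim M_0^{\frac12-\frac3{p+1}}\le1$. Thus
$$\iint a_{M_0}^p|g|\le\Big(\iint a_{M_0}^{p+1}\Big)^{1/2}\Big(\iint a_{M_0}^{p-1}|g|^2\Big)^{1/2}\lesssim T^{1/2}\kappa^{1/2}\|g\|_Y.\tag{4.12}$$
This proves (4.11). Moving a convolution onto $|g|$ shows that (4.11) also holds with $\nu*B_\lambda^p$ in place of $B_\lambda^p$, for any positive measure $\nu$ of mass $O(1)$.

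### Step 4. The high frequencies

We claim that
$$y_M\lesssim d_M+\kappa^{1/2}\Gamma_M\qquad(M>M_0).\tag{4.13}$$

Given $t_0<\dots<t_k$, pair the increments of (4.1) with functions $f_j$ satisfying $\sum\|f_j\|_2^2\le1$. The resulting test function is
$$\sum_j\mathbf 1_{[t_{j-1},t_j)}\,e^{-it|D|}M|D|^{-1}P_Mf_j .$$
It belongs to $V_M$ and has norm $O(1)$, because along any partition each step enters at most two nonzero increments. Hence
$$y_M\lesssim d_M+M^{-1/2}\sup_{\substack{\varphi\in V_M\\ \|\varphi\|_V\le1}}\Big|\iint F(u)\bar\varphi\Big| .$$

Fix such a $\varphi$, so that $\|\varphi\|_Y\le M^{1/2}$. Let $\lambda=\max\{M_0,M/32\}$ and $\ell=u_{\le\lambda}$. We have $|F(u)-F(\ell)|\lesssim(|u|^{p-1}+|\ell|^{p-1})|u-\ell|$. By (4.7), (4.8) and (4.10),
$$\iint|F(u)-F(\ell)||\varphi|\lesssim\kappa M^{1/2}\sum_{\mu>\lambda}y_\mu\lesssim\kappa M^{1/2}\Gamma_M .$$

It remains to treat $F(\ell)$. If $M\le32M_0$, we use $\|\ell(t)\|_{p+1}\lesssim\|w(t)\|_{p+1}\lesssim1$ and argue as in (4.12):
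$$\iint|F(\ell)||\varphi|\lesssim T^{1/2}\kappa^{1/2}M^{1/2}\lesssim\kappa^{1/2}M^{1/2}\Gamma_M.$$
If $M>32M_0$, then $\ell$ has spectrum in $\{|\xi|\le M/16\}$, and $P_{\le M/4}\varphi=0$. So
$$\iint F(\ell)\bar\varphi=\iint\big[(1-P_{\le M/4})F(\ell)\big]\bar\varphi .$$
By Lemma 2, this vanishes if $p=3$. If $p>3$, it is $O(\kappa^{1/2}M^{1/2}\Gamma_M)$ by Lemma 2 and (4.11). This proves (4.13).

To solve (4.13), set
$$b_M=T^{1/2}(M_0/M)^r+M^{-1/2}+N^{s-1}M^{\frac12-s},\qquad\|y\|_b^2=\sum_{M>M_0}(y_M/b_M)^2 .$$
By (4.9) and $s<1$, the norm $\|y\|_b$ is finite.

We also have $\|d\|_b\lesssim1$. For $M>N$ this is the second hypothesis in (4.2). For $M\le N$ it follows from $E(w)(0)\le1$, because $u_M=P_Mw$ for $M\le N/2$ and $u_N=(1-P_{\le N/2})w$.

The three decay exponents in $b_M$ lie in $[s-\frac12,r]$. Therefore
$$\min\{1,(\mu/M)^q\}\,\frac{b_\mu}{b_M}\le\min\Big\{\frac\mu M,\frac M\mu\Big\}^{c},\qquad c=\min\{s-\tfrac12,\ q-r\}>0.$$
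The first term of $\Gamma_M$ is at most $(M_0/M)^{q-r}b_M$. Young's inequality on the dyadic indices now gives $\|\Gamma\|_b\lesssim1+\|y\|_b$.

Thus (4.13) implies $\|y\|_b\lesssim1+\kappa^{1/2}\|y\|_b$. For large $N$ we absorb the last term and obtain
$$\|y\|_b+\|\Gamma\|_b\lesssim1 .$$

By (4.4), $b_M\lesssim N^{s-1}M^{1/2-s}$ for $M\ge N/32$. This proves the second bound in (4.3) on $J$. It also gives
$$\Gamma_{N/32}+\sum_{M>N/32}y_M\lesssim N^{-1/2}.\tag{4.14}$$
Finally, (3.3) and $s>s_c$ give
$$\|z\|_{L^{2(p-1)}_{t,x}}\lesssim\sum_{M>N}M^{s_c-\frac12}y_M\lesssim N^{s_c-1}.$$
So $\|z\|_{L^{2(p-1)}_{t,x}}^{p-1}\le CN^{-(5-p)/2}\le\kappa/2$ for large $N$. This improves the third bound in (4.5).

### Step 5. The localized commutator

Let $\mathcal C=P_{\le N}F(u)-F(w)$, so that
$$w_{tt}-\Delta w+F(w)=-\mathcal C.$$
We claim that, for $\chi=1$ or $\chi=\chi_{\omega,\sigma}$, and for every $\tau'\le\tau$,
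$$\Big|\int_0^{\tau'}\!\!\int\chi\,w_t\,\mathcal C\,dx\,dt\Big|\lesssim\kappa^{1/2}.\tag{4.15}$$

Put $\ell=u_{\le N/32}$, $h=w-\ell$, $B=B_{N/32}$, and
$$W=|u|^{p-1}+|w|^{p-1}+|\ell|^{p-1}+B^{p-1}.$$
By (4.8), (4.10) and (4.14),
$$[W]\lesssim\kappa,\qquad\|h\|_Y+\|z\|_Y+N^{-1}\|h_t\|_Y\lesssim N^{-1/2}.$$
We split $w_t=h_t+\ell_t$.

*The term with $h_t$.* Write
$$\mathcal C=P_{\le N}\big(F(u)-F(\ell)\big)-\big(F(w)-F(\ell)\big)-(1-P_{\le N})F(\ell).$$
By (4.7), the first two terms contribute at most a constant times
$$\iint W\,(|h|+|z|)\,\big(|K_N|*|h_t|+|h_t|\big)\lesssim\kappa N^{-1/2}N^{1/2}=\kappa .$$
The third term vanishes if $p=3$. If $p>3$, Lemma 2 and (4.11) bound its contribution by
$$C\kappa^{1/2}\Gamma_{N/32}\|h_t\|_Y\lesssim\kappa^{1/2}.$$

*The term with $\ell_t$.* The function $g=\chi\ell_t$ has spectrum in $\{|\xi|\le N/8\}$ and satisfies $|g|\le NB$. Since $P_{\le N}g=g$, at each time
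$$\int g\,\mathcal C=\int g\,\big(F(u)-F(w)\big)=\int g\,z\,F'(\ell)+\int g\,\mathcal R,$$
where
$$\mathcal R=z\int_0^1\big(F'(w+\rho z)-F'(\ell)\big)\,d\rho.$$
We have $|\mathcal R|\lesssim(|u|+|w|+|\ell|)^{p-2}|z|(|h|+|z|)$. Hence
$$\iint|g\mathcal R|\lesssim N\iint W|z|(|h|+|z|)\lesssim\kappa .$$

For the linear Taylor term, note that $gz$ has spectrum in $\{|\xi|\ge7N/8\}$. Thus
$$\int gz\,F'(\ell)=\int gz\,(1-P_{\le N/4})F'(\ell).$$
Since $\ell$ has spectrum in $\{|\xi|\le N/16\}$, Lemma 2 applies. For $p=3$ the integral vanishes. For $p>3$, Young's inequality and (4.11) bound its contribution by a constant times
$$N\iint|z|\,B\,(\nu_{N/4}*B^{p-1})\lesssim N\iint|z|\,(B^p+\nu_{N/4}*B^p)\lesssim N\kappa^{1/2}\Gamma_{N/32}\|z\|_Y\lesssim\kappa^{1/2}.$$
This proves (4.15).

### Step 6. Closing the bootstrap

Let $e$ be the energy density of $w$. The function $w$ is $C^2$ in time with values in every $H^k$, and
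$$\partial_te-\operatorname{div}(w_t\nabla w)=-w_t\,\mathcal C .$$
By (4.15) with $\chi=1$, we get $\sup_JE(w)\le1+C\kappa^{1/2}\le\frac54$ for large $N$.

Now take $\chi=\chi_{\omega,\sigma}$. Since $\nabla\chi=-\omega\,\partial_t\chi$, integration by parts gives
$$\iint\partial_t\chi\,(e+w_t\,\omega\cdot\nabla w)=\Big[\int\chi e\,dx\Big]_{t=0}^{t=\tau}+\iint\chi w_t\,\mathcal C\le\frac54+C\kappa^{1/2}\le\frac32 .$$
On the left side,
$$e+w_t\,\omega\cdot\nabla w=\tfrac12|Z_\omega w|^2+\tfrac1{p+1}|w|^{p+1}.$$
So the first two bounds in (4.5) improve as well. By continuity, (4.5) and (4.3) hold on $[0,T]$. ∎

## 5. Proof of Theorem 1

Let $\beta=\frac{1-s}{s-s_c}$. For $p>3$, the condition $s>s_p$ is equivalent to $\beta<2p-1$. So in all cases we can choose $\theta>\beta$ that is allowed in Proposition 6. For $p=3$, we may take $\theta$ arbitrarily large.

**A priori bound.** Let $u$ be a finite-energy solution with $\|u[0]\|_{\mathcal H^s}\le A$. By Hölder's and Sobolev's inequalities,
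$$\|f\|_{p+1}^{p+1}\le\|f\|_6^2\,\|f\|_{3(p-1)/2}^{p-1}\lesssim\|\nabla f\|_2^2\,\|f\|_{\dot H^{s_c}}^{p-1}.$$
Hence, for dyadic $R\ge1$,
$$E(u_{\le R})(0)\lesssim_AR^{2(1-s)},\qquad\sum_{M>R}M^{2s}\|U_M(0)\|_2^2\lesssim A^2 .$$

For dyadic $\Lambda\ge1$, the function $u^\Lambda(t,x)=\Lambda^{-2/(p-1)}u(t/\Lambda,x/\Lambda)$ also solves (1.1). With $R=N\Lambda$,
$$E(P_{\le N}u^\Lambda)(\Lambda t)=\Lambda^{-2(1-s_c)}E(u_{\le R})(t),$$
$$\sum_{M>N}M^{2s}\|U_M^\Lambda(\Lambda t)\|_2^2=\Lambda^{-2(s-s_c)}\sum_{M>R}M^{2s}\|U_M(t)\|_2^2 .$$
Thus $u^\Lambda$ satisfies (4.2) as soon as $\Lambda^{s-s_c}\ge C_AN^{1-s}$. We choose such a $\Lambda$ with $\Lambda\sim_AN^\beta$.

Proposition 6 now gives, for $0\le t\le N^\theta/\Lambda$,
$$E(u_{\le R})(t)\le2\Lambda^{2(1-s_c)},\qquad\sum_{M>R}M^{2s}\|U_M(t)\|_2^2\lesssim_A1 .$$
In particular $\|\nabla_{t,x}u(t)\|_{H^{s-1}}\lesssim_AN^{\beta(1-s_c)}$ on this interval.

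Given $t\ge0$, choose $N\sim_A(1+t)^{1/(\theta-\beta)}$ large enough that Proposition 6 applies and $t\le N^\theta/\Lambda$. This proves (1.2) with
$$\gamma=\frac{\beta(1-s_c)}{\theta-\beta}.$$
Negative times follow by time reversal. For $p=3$, the exponent $\gamma$ tends to $0$ as $\theta\to\infty$. Integrating $u_t$ in time, we also obtain
$$\|u[t]\|_{\mathcal H^s}\lesssim_A(1+|t|)^{1+\gamma}.\tag{5.1}$$
None of these constants depends on the energy of $u$.

**Rough data.** Fix $A$ and $T$. By (5.1), all finite-energy solutions with $\|u[0]\|_{\mathcal H^s}\le A$ stay in one ball of $\mathcal H^s$ on $[-T,T]$. So (L) can be applied on a fixed finite number of consecutive intervals covering $[-T,T]$.

It follows that, on these data, the solution map is Lipschitz from the $\mathcal H^s$ metric into $C([-T,T];\mathcal H^s)\cap L^{2(p-1)}_{t,x}$. Finite-energy data are dense in the ball of radius $A$, so the map extends to the whole ball with the same Lipschitz constant.

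The limits solve (1.1), since convergence of $u$ in $L^{2(p-1)}_{t,x}$ implies convergence of $F(u)$ in $L^{2(p-1)/p}_{t,x}$. They satisfy (1.2), and they are unique by (L). Since $A$ and $T$ are arbitrary, the theorem follows. ∎
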